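\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\wh}{\widehat}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\kb}{\bar k}

\begin{document}

\title[Seifert fibered surgeries over the projective plane]{The realization problem for Seifert fibered spaces over the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
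Prism manifolds are Seifert fibered over $\RP^2$ with at most one exceptional fiber, and it is known which of them arise by integral surgery on knots in $S^3$. We extend this classification to all Seifert fibered spaces over $\RP^2$. No space with three or more exceptional fibers arises, and those with exactly two form four explicit families and three sporadic examples. Every knot with such a surgery has the knot Floer homology of a doubly primitive or primitive/Seifert-fibered knot with the same surgery. The proof combines Reidemeister torsion with the three distance theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An orientable Seifert fibered space over $\RP^2$ with at most one exceptional fiber is a prism manifold, a lens space, or $\RP^3\#\RP^3$. With two or more exceptional fibers it has infinite fundamental group and contains an essential torus. The realization problem for prism manifolds is thus the first case of the following question.

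\begin{ques}\label{ques}
Which Seifert fibered spaces over $\RP^2$ result from integral surgery on a knot in $S^3$?
\end{ques}

For at most one exceptional fiber the answer is known. Greene~\cite{GreeneLens} settled the lens spaces. Ballinger, Hsu, Mackey, Ni, Ochse and Vafaee~\cite{PrismI} listed the realizable prism manifolds $P(p,q)$ with $q<0$, and Ballinger, Ni, Ochse and Vafaee~\cite{PrismII,PrismIII} treated $q>0$. In each case the knot has the knot Floer homology of a primitive/primitive (P/P) knot~\cite{Berge} or a primitive/Seifert-fibered (P/SF) knot~\cite{Dean} with the same surgery.

With two exceptional fibers there are known examples. Cables of torus knots give some (see \cite{MM}), and Eudave-Mu\~noz~\cite{EM} found hyperbolic ones (see also \cite{DEMM}). The classification of P/SF knots by Berge and Kang~\cite{BergeKang} includes knots whose Seifert side fibers over the M\"obius band. In the direction of obstructions, DeYeso~\cite{DeYeso} studied $8$--surgeries on genus two knots that contain a Klein bottle. To our knowledge, neither a list of the realizable manifolds nor a bound on their number of exceptional fibers was known.

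Let $Y$ be an oriented Seifert fibered space over $\RP^2$ with $H_1(Y)$ cyclic. The indices $a_1,\dots,a_n$ of its exceptional fibers are pairwise coprime. Put $q=a_1\cdots a_n$. Then $|H_1(Y)|=4q$, and the Euler number of $Y$ is $p/q$ for an integer $p$ prime to $2q$. These numbers determine $Y$, and we write
\[
Y=Q(a_1,\dots,a_n;p).
\]
Our sign convention, given in Section~\ref{sec:background}, makes $Q(q;\pm p)$ the prism manifold $P(p,\pm q)$ for $p>1$. The main theorem of \cite{PrismI} is therefore the case $n\le1$, $p<-1$ of Question~\ref{ques}. Our main result answers the question for every $n\ge2$.

\begin{theorem}\label{thm:main}
Let $Y$ be an oriented Seifert fibered space over $\RP^2$ with $n\ge2$ exceptional fibers. Then $Y$ is a positive integral surgery on a knot in $S^3$ if and only if $n=2$ and $Y$ is one of the manifolds $Q(a,b;p)$ in Table~\ref{table}. Moreover, if $Y\cong S^3_{4q}(K)$, then there is a P/P or P/SF knot $K_0$ such that $S^3_{4q}(K_0)\cong Y$ and $\wh{HFK}(K_0)\cong\wh{HFK}(K)$.
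\end{theorem}

\begin{table}[ht]\centering
\caption{The realizable manifolds $Q(a,b;p)$. In every row $a,b\ge2$ and $q=ab$. In Types 1 and 2, the integers $\alpha,\beta,l,r$ may have either sign, and $a=|\alpha|$, $b=|\beta|$. The rows may overlap.}\label{table}
\renewcommand{\arraystretch}{1.5}
{\small
\begin{tabular}{@{}llll@{}}\toprule
Type & Indices & $s$ & $p$\\ \midrule
{\bf 0} & $\gcd(a,b)=1$ & $1$ & $1\pm2q$\\
{\bf 1} & $\beta=\frac{ls-1}2$, \ $\alpha\equiv l \ (\mathrm{mod}\ b)$, \ $l$ odd, \ $|l|\ge3$ & odd, $\ge3$ & $1+\alpha(l-s)$\\
{\bf 2} & $\beta=\alpha rs+1$, \ $r\equiv2\ (\mathrm{mod}\ s)$ & odd, $\ge3$ & $1+\alpha\left(2\alpha r+rs-\frac{r-2}s\right)$\\
{\bf 3} & $4\mid b$, \ $a\equiv\frac b2\pm1\ (\mathrm{mod}\ b)$ & $b-1$ & $1$\\
{\bf Sporadic} & $(a,b)=(2,13),\ (2,19),\ (2,23)$ & $11,\ 17,\ 19$ & $-3,\ 5,\ 13$\\ \bottomrule
\end{tabular}}
\end{table}

Combined with \cite{GreeneLens,PrismI,PrismII,PrismIII}, which we quote and do not reprove, this removes the restriction on the number of fibers from the main theorem of \cite{PrismI}.

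\begin{cor}\label{cor:all}
If an integral surgery on $K\subset S^3$ is Seifert fibered over $\RP^2$, then the same surgery on some P/P or P/SF knot $K_0$ gives the same oriented manifold, and $\wh{HFK}(K_0)\cong\wh{HFK}(K)$.
\end{cor}

Gordon and Luecke~\cite{GL} proved that a surgery on a hyperbolic knot is integral if the resulting manifold contains a Klein bottle. So for hyperbolic knots the slope need not be restricted.

\begin{cor}\label{cor:hyp}
If a Dehn surgery on a hyperbolic knot in $S^3$ is Seifert fibered over $\RP^2$, then the fibration has at most two exceptional fibers.
\end{cor}

Our obstruction is not a lattice embedding condition. It comes from the Reidemeister torsion of $Y$, which we compute once from the surgery description and once from the Seifert fibration. Since $K$ is an L-space knot, the comparison shows that certain differences of a periodic function have small oscillation. This forces $n=2$, and it forces two pairs of intervals in $\Z/b$ to interlace under a rotation. The interlacing problem can be solved by hand. Its solution determines the homology class of the dual knot, which explains the parameter $s$ in Table~\ref{table}.

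\begin{definition}\label{def:type}
Suppose that $Y=Q(a,b;p)\cong S^3_{4q}(K)$. Let $\mu\in H_1(Y)$ be the class of a meridian of $K$, and let $x\in H_1(Y)$ be the class of a lift of a one-sided simple closed curve in the base that avoids the cone points. We say that $K$ has \emph{type $(a,b,s)$} if, for some choice of $x$,
\[
\mu\equiv\pm x \pmod{2aH_1(Y)},\qquad \mu\equiv\pm sx\pmod{2bH_1(Y)}.
\]
A triple $(a,b,s)$ is \emph{admissible} if it occurs in Table~\ref{table}.
\end{definition}

\begin{theorem}\label{thm:type}
If a positive integral surgery on $K$ is Seifert fibered over $\RP^2$ with $n\ge2$ exceptional fibers, then $n=2$ and $K$ has an admissible type. Conversely, for each entry $(a,b,s,p)$ of Table~\ref{table}, some P/P or P/SF knot of type $(a,b,s)$ has $Q(a,b;p)$ as its $4q$--surgery.
\end{theorem}

\subsection{Relation to earlier work}
Several ingredients are adapted from elsewhere. Kadokami~\cite{Kadokami} used abelian torsion to obstruct Seifert fibered surgeries. Lemma~\ref{lem:genus} is Greene's genus bound~\cite{GreeneCabling}, applied to a different four-manifold. For prism manifolds, Lemma~\ref{lem:halves}(1) and the bound $p\le2q+1$ appear in \cite[Section~2]{PrismIII}, where they rest on an inequality of Ni and Wu~\cite{NiWu}. The identity $|p|=|\Delta_K(-1)|$ for prism manifolds is due to Ni and Zhang~\cite{NiZhang}. The idea of comparing $P(p,q)$ with a lens space of order $q$ is also present in \cite{PrismIII}. The new steps are Lemma~\ref{lem:halves}(2) and the analysis in Section~\ref{sec:interlace}.

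We construct the knots $K_0$ directly, so the proof does not depend on the unpublished list in \cite{BergeKang}. Since they are P/P or P/SF, they should appear in \cite{Berge} or \cite{BergeKang}, and we expect them to include the examples of \cite{EM}. We have not made this comparison, and we do not claim that the knots are new. As in \cite{PrismI}, it remains open whether $K$ itself must be P/P or P/SF.

\subsection{Organization}
Section~\ref{sec:background} collects the topology of the manifolds $Q(a_1,\dots,a_n;p)$ and the input from Heegaard Floer homology. Section~\ref{sec:torsion} derives three inequalities from the torsion, and Section~\ref{sec:interlace} solves them. Section~\ref{sec:p} shows that the type determines $p$ and the Alexander polynomial. Section~\ref{sec:knots} constructs the knots and proves the main results.

\section{Background}\label{sec:background}

\subsection{Seifert fibered spaces over $\RP^2$}
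We refer to \cite{Orlik} for the classification of Seifert fibrations. Write $Y=N\cup M$, where $N$ is the preimage of a M\"obius band without cone points, and $M$ fibers over a disk with $n$ cone points. Thus $N$ is the twisted $I$--bundle over the Klein bottle. Choose a section of $N$. Let $x$ be its core, $f$ its boundary, and $h$ a regular fiber. Then
\[
H_1(N)=\langle x,h\mid 2h\rangle,\qquad f=2x .
\]

Suppose that $H_1(Y)$ is cyclic. If a prime $\ell$ divided two of the $a_i$, then $H_1(Y;\Z/\ell)/\langle h\rangle$ would have rank at least two. So the $a_i$ are pairwise coprime. The manifold $M$ is a union of $n$ solid tori along $n-1$ vertical annuli. It follows that $H_1(M)\cong\Z$, and that for a generator $\gamma$ the exceptional fibers represent $\pm(q/a_i)\gamma$ and $h=\pm q\gamma$.

Write $f=p\gamma$, and let $f'$ be a parallel copy of $f$ on $\partial N$. The class $2h$ bounds a vertical annulus in $N$, which meets $f'$ twice once $f'$ is pushed into $N$. Hence the rational linking number $\lk(f,f')$ is $\pm p/q$. We choose the sign of $\gamma$ so that
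\begin{equation}\label{eq:euler}
\lk(f,f')=-p/q .
\end{equation}
The number $p/q$ is the Euler number of the fibration, and $\gcd(p,q)=1$. Because the $a_i$ are pairwise coprime, they and $p$ determine the Seifert invariants, hence the oriented manifold $Y$. For the prism manifold $P(p,q)$ of \cite{PrismI}, the curve $f$ is a regular fiber of the fibration over $S^2$ and has self-linking $-p/q$. This gives the identification stated in the introduction.

We have $H_1(Y)=\langle\gamma,x\mid 2q\gamma,\ 2x-p\gamma\rangle$. As this group is cyclic, $p$ is odd. Therefore $x$ generates $H_1(Y)\cong\Z/4q$, the class $\gamma$ has order $2q$, and $h$ has order $2$.

\medskip
\emph{From now until the end of Section~\ref{sec:p}, we assume that $n\ge2$ and $Y\cong S^3_{4q}(K)$.} In particular $q\ge6$. Write $x=k\mu$ with $k$ an odd integer, and choose $\kb$ with $k\kb\equiv1\pmod{2q}$.

\begin{lemma}\label{lem:linking}
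We have $p\equiv k^2+2q\pmod{4q}$, $\gamma=2\kb\mu$, and $|p|=|\Delta_K(-1)|$.
\end{lemma}

\begin{proof}
The curve $f$ is a $(2,w)$--cable of $x$, with $w$ odd, relative to a push-off $x'$. So $\lk(f,f')=4\lk(x,x')+2w$, and \eqref{eq:euler} gives $\lk(x,x')\equiv-\frac p{4q}+\frac12\pmod1$. The self-linking of $\mu$ is $-\frac1{4q}$ modulo $1$. This proves the first claim. The second follows from $p\gamma=2k\mu$ and $p\equiv k^2\pmod{2q}$.

The double cover $\widetilde Y$ of $Y$ consists of two copies of $M$, glued by a map that preserves $f$ and reverses $h$. So $|H_1(\widetilde Y)|=2q|p|$. It is also the $2q$--surgery on the lift of $K$ to the double branched cover, so $|H_1(\widetilde Y)|=2q|\Delta_K(-1)|$.
\end{proof}

\subsection{Input from Heegaard Floer homology}
Boyer, Gordon and Watson~\cite{BGW} proved that every orientable Seifert fibered space over $\RP^2$ is an L-space. So $K$ is an L-space knot. Write
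\[
\Delta_K(T)=\sum_i\delta_iT^i,\qquad \delta_{-i}=\delta_i,\quad \Delta_K(1)=1,
\]
and put $t_i=\sum_{j\ge1}j\delta_{i+j}$ for all $i\in\Z$. Then $t_{-i}=t_i+i$ and $t_{i-1}-2t_i+t_{i+1}=\delta_i$. By \cite{OSzLens}, $\Delta_K$ determines $\wh{HFK}(K)$, its degree is the genus $g$ of $K$, and its nonzero coefficients are $\pm1$ and alternate in sign. Consequently
\begin{equation}\label{eq:Lspace}
|\delta_i|\le1,\qquad t_i-t_{i+1}\in\{0,1\},\qquad t_i=0\iff i\ge g .
\end{equation}
Label a Spin$^c$ structure on $Y$ by $i\in\Z/4q$ if it extends to the surgery trace $W$ with $\langle c_1,[\Sigma]\rangle+4q\equiv2i\pmod{8q}$, where $[\Sigma]$ generates $H_2(W)$. By \cite{OSzRat}, the correction terms are
\begin{equation}\label{eq:d}
4d(Y,i)=\frac{(4q-2i)^2}{4q}-1-8t_i\qquad(0\le i\le2q).
\end{equation}

\begin{lemma}\label{lem:genus}
The number $\kappa=2q-g$ satisfies $\kappa\ge\sqrt q$. In particular $\kappa\ge3$.
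\end{lemma}

\begin{proof}
Filling $N$ along $h$ gives $S^1\times S^2$, and filling $M$ along $h$ gives a connected sum $Y'$ of lens spaces. Glue $M\times I$ to $S^1\times B^3$ by identifying $\partial M\times I$ with a collar of $\partial N\subset S^1\times S^2$. The result is a cobordism between $Y$ and $Y'$. The map $H_1(\partial M)\to H_1(M)\oplus H_1(S^1\times B^3)$ sends $h$ to $(\pm q,0)$ and $f$ to $(p,2)$. It is a rational isomorphism, so the cobordism has $b_1=b_2=0$. Since $Y'$ bounds a negative definite plumbing with either orientation, $Y$ bounds a negative definite four-manifold $X$ with $b_1(X)=0$.

By Donaldson's theorem~\cite{Donaldson}, the intersection form of $X\cup-W$ is $-\Z^{m}$, where $m=b_2(X)+1$. The class $[\Sigma]$ becomes a vector $(\sigma_1,\dots,\sigma_m)$ with $\sum\sigma_j^2=4q$. Put $L=\sum|\sigma_j|$, so that $2\sqrt q\le L\le4q$. Choose a Spin$^c$ structure $\mathfrak s$ on $X\cup-W$ whose first Chern class, modulo torsion, has all coordinates $\pm1$ and evaluates to $-L$ on $[\Sigma]$. It restricts on $Y$ to the label $i=2q-L/2$, and $c_1(\mathfrak s|_X)^2=-m+L^2/4q$. The inequality $c_1(\mathfrak s|_X)^2+b_2(X)\le4d(Y,i)$ of \cite[Theorem~9.6]{OSzAbs} and \eqref{eq:d} give $t_i\le0$. Hence $g\le2q-L/2$.
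\end{proof}

\subsection{Reidemeister torsion}\label{ss:torsion}
For a character $\chi\colon H_1(X)\to\mathbb C^*$ of a finite complex, let $\tau^\chi(X)$ be the torsion, set to $0$ if the twisted chain complex is not acyclic. We fix the lifts, orientations and order of the cells once for all $\chi$. Another choice changes $\tau^\chi$ by $\pm\chi(y)$, where \emph{the sign and the class $y$ do not depend on $\chi$}. We write $\doteq$ for equality up to such a factor. For functions of a root of unity $\zeta$, this is a factor $\pm\zeta^m$ with the sign and $m$ fixed.

We use the following standard facts~\cite{Turaev}. Torsion is invariant under homeomorphisms and collapses. It is multiplicative when manifolds are glued along a torus on which $\chi$ is nontrivial. If $X$ is a three-manifold with torus boundary and $H_1(X)\cong\Z$, and $\chi$ sends a generator to $z\ne1$, then $\tau^\chi(X)\doteq\Delta_X(z)/(z-1)$.

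The decomposition of $M$ into solid tori shows that $\Delta_M(T)/(T-1)$ is, up to a unit,
\begin{equation}\label{eq:tauM}
\tau_M(T)=\frac{(T^q-1)^{n-1}}{\prod_{i=1}^n(T^{q/a_i}-1)}.
\end{equation}
The only pole of this rational function is $T=1$. The piece $N$ collapses to the Klein bottle $\langle x,h\mid hxhx^{-1}\rangle$, so for $\chi(x)\ne1$,
\begin{equation}\label{eq:tauN}
\tau^\chi(N)\doteq\frac{1+\chi(h)\chi(x)}{1-\chi(x)}.
\end{equation}

\section{The torsion function}\label{sec:torsion}

For a real function $F$ on $\Z/m$, define
\[
\wh F(z)=\sum_iF(i)z^i\quad(z^m=1),\qquad \nabla_uF(i)=F(i)-F(i-u),\qquad \osc F=\max F-\min F .
\]
The transform of $\nabla_uF$ is $(1-z^u)\wh F(z)$. The values of $\wh F$ at $z\ne1$ determine $F$ up to an additive constant. A factor $\pm z^j$ in $\wh F$ corresponds to a translation and a change of sign, so it does not affect $\osc F$.

The expression $t_{2q-j}-j^2/8q$ is unchanged by $j\mapsto4q-j$, and it equals $-j^2/8q$ for $j\le\kappa$. So there is a function $D$ on $\Z/4q$ with
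\begin{equation}\label{eq:D}
D(j)=t_{2q-j}-\frac{j^2}{8q}\qquad(-\kappa\le j\le4q+\kappa).
\end{equation}
It satisfies
\begin{equation}\label{eq:second}
D(j-1)-2D(j)+D(j+1)=\delta_{2q-j}-\frac1{4q}\qquad(0\le j<4q).
\end{equation}
Since $g<2q$, this gives $\wh D(\zeta)\doteq\Delta_K(\zeta)/(\zeta-1)^2$ for $\zeta\ne1$. By the gluing formula for the knot exterior and the surgery solid torus, the right side is the torsion of $Y$ at the character $\mu\mapsto\zeta$.

If $\zeta\ne\pm1$, this character is nontrivial on $f$. We may then compute the torsion from $Y=N\cup M$, using \eqref{eq:tauM}, \eqref{eq:tauN} and Lemma~\ref{lem:linking}. So there are a sign $\epsilon$ and an integer $m$ such that
\begin{equation}\label{eq:main}
\wh D(\zeta)=\epsilon\zeta^m\,\tau_M(\zeta^{2\kb})\,\frac{1+\zeta^{2q+k}}{1-\zeta^k}\qquad(\zeta^{4q}=1,\ \zeta\ne\pm1).
\end{equation}

\begin{lemma}\label{lem:halves}
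The following hold.
\begin{enumerate}
\item If $j\equiv q\pmod2$, then $D(j+2q)=D(j)$.
\item The quantity $D(j)+D(j+2q)-D(j-k)-D(j+k)$ is the same for all $j\not\equiv q\pmod2$.
\item The function $F(i)=D(q+2i)$ on $\Z/q$ satisfies $\wh F(z)\doteq\tau_M(z^{\kb})/(1-z^k)$ for $z\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\zeta^{2q}=-1$, the last fraction in \eqref{eq:main} equals $1$, so $\wh D(-\zeta)=(-1)^m\wh D(\zeta)$. Hence $D(j+2q)-D(j)$ vanishes whenever $j\not\equiv m\pmod2$. By \eqref{eq:D}, this difference is congruent to $(j+q)/2$ modulo $\Z$, so it cannot vanish when $j\not\equiv q\pmod2$. Therefore $m\not\equiv q\pmod2$, and (1) follows.

Now let $\zeta^{2q}=1$ and $\zeta\ne\pm1$. Equation~\eqref{eq:main} becomes
\[
\sum_{j\in\Z/2q}\big(D(j)+D(j+2q)\big)\zeta^j=(2+\zeta^k+\zeta^{-k})\,\Gamma(\zeta),\qquad
\Gamma(\zeta)=\frac{\epsilon\zeta^{m+k}\tau_M(\zeta^{2\kb})}{1-\zeta^{2k}}.
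\]
As $k$ is odd, $\Gamma(-\zeta)=(-1)^q\Gamma(\zeta)$. Comparing $\zeta$ with $-\zeta$, we see that the terms with $j\equiv q\pmod2$ sum to $2\Gamma(\zeta)$, and the others sum to $(\zeta^k+\zeta^{-k})\Gamma(\zeta)$. By (1), the first statement says that $\Gamma(\zeta)=\zeta^q\wh F(\zeta^2)$, which proves (3). The second then says that the function in (2), extended by zero to $\Z/2q$, has vanishing transform away from $\pm1$. This proves (2).
\end{proof}

\begin{prop}\label{prop:osc}
We have
\[
\osc\nabla_1F\le2-\frac1{\sqrt q},\qquad
\osc\nabla_1\nabla_1F\le2,\qquad
\osc\nabla_{(k+1)/2}\nabla_{(k-1)/2}F\le1 .
\]
Moreover, $|p|\le2q+1$.
\end{prop}

\begin{proof}
In this proof $j\not\equiv q\pmod2$. Put $\lambda(j)=t_{2q-j-1}-t_{2q-j+1}$, which lies in $\{0,1,2\}$ by \eqref{eq:Lspace}. The values of $\nabla_1F$ are the numbers
\[
w(j)=D(j+1)-D(j-1)=\lambda(j)-\frac j{2q}\qquad(-\kappa<j<4q+\kappa).
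\]
By Lemma~\ref{lem:halves}(1), $w$ has period $2q$. So for $-\kappa<j<2q+\kappa$ we have $\lambda(j+2q)=\lambda(j)+1$, and therefore $\lambda(j)\in\{0,1\}$. It follows that $w(j+2)-w(j)+1/q\in\{-1,0,1\}$ for $0\le j<2q$. This is the second inequality.

Next, $\lambda(j)=0$ for $|j|<\kappa$, and hence $\lambda(j)=1$ for $|j-2q|<\kappa$. So $|w(j)|\le1-\kappa/2q$ for $0\le j<2q$. The first inequality now follows from Lemma~\ref{lem:genus}.

For $0\le j<2q$, put $\theta_j=\delta_{2q-j}+\delta_{-j}$. Modulo $2$ we have $\theta_j\equiv\lambda(j)+\lambda(j+2q)\equiv1$. Since $|\delta_i|\le1$, this forces $\theta_j=\pm1$. Add \eqref{eq:second} at $j$ and at $j+2q$, and apply Lemma~\ref{lem:halves}(1) and (2). The result is
\[
\tfrac12\theta_j=D(j-1)+D(j+1)-D(j-k)-D(j+k)+\text{constant}.
\]
Up to sign, translation and the constant, the right side is $\nabla_{(k+1)/2}\nabla_{(k-1)/2}F$. This is the third inequality.

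Finally, the sum $\Theta$ of the $q$ numbers $\theta_j$ is the sum of all $\delta_i$ with $i\not\equiv q\pmod2$. So $|p|=|\Delta_K(-1)|=|1-2\Theta|\le2q+1$.
\end{proof}

\section{Interlacing intervals}\label{sec:interlace}

In this section we prove the first half of Theorem~\ref{thm:type}.

\subsection{The number of exceptional fibers}
Let $z^q=1$ and $z\ne1$. The numerator of \eqref{eq:tauM} vanishes to order $n-1$ at $z$, and at most $n-1$ factors of the denominator vanish there. Exactly $n-1$ of them vanish if and only if $z^{a_i}=1$ for some $i$. In that case $\tau_M(z)=(q/a_i)/(z^{q/a_i}-1)$, and otherwise $\tau_M(z)=0$. By Lemma~\ref{lem:halves}(3), we can therefore write $F=F_1+\dots+F_n$, where $F_i$ is a function on $\Z/a_i$ with
\begin{equation}\label{eq:Fi}
\wh F_i(z)\doteq\frac1{(1-z^k)(1-z^{\kb q/a_i})}\qquad(z^{a_i}=1,\ z\ne1).
\end{equation}
By the Chinese remainder theorem, the oscillation of a sum of functions on the groups $\Z/a_i$ is the sum of their oscillations.

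\begin{lemma}\label{lem:integer}
For all integers $u,v$, the number $\osc\nabla_u\nabla_vF_i$ is an integer. It is zero only if $a_i$ divides $u$ or $v$.
\end{lemma}

\begin{proof}
Both $k$ and $\kb q/a_i$ are units modulo $a_i$. So $(1-z^u)(1-z^v)\wh F_i(z)$ agrees with a polynomial in $\Z[z]$ at all $a_i$--th roots of unity $z\ne1$. Hence $\nabla_u\nabla_vF_i$ is an integer-valued function plus a constant. If it is constant, then $(1-z^u)(1-z^v)=0$ at a primitive $a_i$--th root of unity.
\end{proof}

\begin{prop}\label{prop:two}
We have $n=2$, and the two indices can be named $a$ and $b$ so that $k\equiv\pm1\pmod{2a}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:integer}, $\osc\nabla_1\nabla_1F_i\ge1$ for each $i$. The second inequality of Proposition~\ref{prop:osc} gives $n=2$, with $\osc\nabla_1\nabla_1F_i=1$ for both $i$. By the third inequality, one of the two functions $\nabla_{(k+1)/2}\nabla_{(k-1)/2}F_i$ is constant. The corresponding index divides $(k+1)/2$ or $(k-1)/2$.
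\end{proof}

\begin{rmk}
Lemma~\ref{lem:genus} is where we use that the ambient manifold is $S^3$ rather than another L-space homology sphere. Some such input is needed. A suitable $2$--cable of a regular fiber of $\Sigma(2,3,5)$ has an integral surgery that fibers over $\RP^2$ with indices $2,3,5$.
\end{rmk}

Write $F=F_a+F_b$. Let $s$ be the odd integer with $0<s<b$ and $s\equiv\pm\kb\pmod{2b}$. Then $K$ has type $(a,b,s)$, and it remains to show that this triple is admissible. Put
\[
\sigma=\min(s,b-s),\qquad \nu=\frac{s-1}2,\qquad \rho\equiv as^2\pmod b\quad\text{with }0<\rho<b .
\]
The function $\Phi(y)=F_b(ky)$ on $\Z/b$ has transform
\begin{equation}\label{eq:Phi}
\wh\Phi(\xi)=\wh F_b(\xi^{\kb})\doteq\frac1{(1-\xi)(1-\xi^\rho)} .
\end{equation}
Under this change of variable, $\nabla_u$ becomes $\nabla_{\kb u}$. Modulo $b$ we have $\kb\equiv\pm\sigma$, and the two numbers $\kb(k\pm1)/2$ are congruent to $\nu+1$ and $-\nu$ in some order. Hence
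\begin{equation}\label{eq:Phiosc}
\osc\nabla_\sigma\nabla_\sigma\Phi=1,\qquad \osc\nabla_{\nu+1}\nabla_\nu\Phi\le1 .
\end{equation}
Since $k\equiv\pm1\pmod a$, the transform of $\nabla_1F_a$ is $\doteq1/(1-z^{\kb b})$. The function $y\mapsto-y/a$ on $\{0,\dots,a-1\}$ has transform $1/(1-z)$. So $\osc\nabla_1F_a=1-1/a$, and Proposition~\ref{prop:osc} gives
\begin{equation}\label{eq:Phiosc1}
\osc\nabla_\sigma\Phi\le1+\frac1a-\frac1{\sqrt{ab}} .
\end{equation}

\subsection{The first pair of intervals}
We write $[u,v)$ for the set of integers $y$ with $u\le y<v$.

\begin{definition}
Two disjoint subsets of $\Z/b$ \emph{interlace} if the cyclic sequence $0,\rho,2\rho,\dots$ visits them alternately.
\end{definition}

This notion does not change when $\rho$ is replaced by $-\rho$.

\begin{lemma}\label{lem:interlace}
The intervals $[0,\sigma)$ and $[\sigma,2\sigma)$ interlace. If $s\ge3$, so do $[0,\nu)$ and $[\nu+1,s)$.
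\end{lemma}

\begin{proof}
Let $(u,v)$ be $(\sigma,\sigma)$ or $(\nu+1,\nu)$, and put $\Psi=\nabla_u\nabla_v\Phi$. By \eqref{eq:Phi}, the transform of $\nabla_\rho\Psi$ is $\doteq(1-\xi^u)(1+\xi+\dots+\xi^{v-1})$. So, up to sign and translation, $\nabla_\rho\Psi$ is $1$ on $[0,v)$, is $-1$ on $[u,u+v)$, and is $0$ elsewhere. If two successive nonzero values along the cycle $0,\rho,2\rho,\dots$ were equal, we would have $\osc\Psi\ge2$. This contradicts \eqref{eq:Phiosc}.
\end{proof}

We recall the three distance theorem of S\'os~\cite{Sos}. Suppose that the points $i\vartheta\in\R/\Z$, $0\le i<m$, are distinct. Let $u$ and $v$ be the indices of the points just after and just before $0$ in the cyclic order. Then the successor of the point with index $i$ has index
\[
i+u\ \text{ if }i<m-u,\qquad i+u-v\ \text{ if }m-u\le i<v,\qquad i-v\ \text{ if }i\ge v .
\]

\begin{lemma}\label{lem:r}
Suppose that $\sigma\ge2$. There is an integer $r\ge1$ such that
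\[
r\rho\equiv\pm\sigma\pmod b,\qquad r\sigma\le b,\qquad\gcd(r,\sigma)=1 .
\]
In particular $ar\sigma\equiv\pm1\pmod b$.
\end{lemma}

\begin{proof}
Apply the three distance theorem with $m=2\sigma$ and $\vartheta=\rho^{-1}/b$, where $\rho^{-1}$ is an inverse of $\rho$ modulo $b$. The successor map is the first return map of $y\mapsto y+\rho$ to $[0,2\sigma)$. Interlacing gives $u,v\ge\sigma$. Suppose that $u,v>\sigma$. Then both $\sigma-1$ and $\sigma$ lie in the middle range. The successor of $\sigma-1$ is at least $\sigma$, so $u>v$. The successor of $\sigma$ is less than $\sigma$, so $u<v$. This is a contradiction.

So, after replacing $\rho$ by $-\rho$ within this proof if necessary, $u=\sigma$. Every $y\in[0,\sigma)$ then first returns at $y+\sigma$, after the same number $r$ of steps. Thus $r\rho\equiv\sigma$, and the residues $y+j\rho$ with $0\le y<\sigma$ and $0\le j<r$ are distinct. Hence $r\sigma\le b$. A common divisor $d>1$ of $r$ and $\sigma$ would be a unit modulo $b$ and would give $(r/d)\rho\equiv\sigma/d$, contradicting distinctness. The last claim follows from $\rho\equiv a\sigma^2$.
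\end{proof}

\begin{lemma}\label{lem:b}
If $\sigma\ge2$ and $r\ge2$, then $b=ar\sigma\pm1$.
\end{lemma}

\begin{proof}
Substitute $\xi=z^r$ in the transform of $\nabla_\sigma\Phi$. By \eqref{eq:Phi}, it becomes
\[
\doteq\frac{1-z^{r\sigma}}{(1-z^r)(1-z^\sigma)}=\frac1{1-z}-\sum_{y\notin S}z^y .
\]
Here $S$ is the semigroup generated by $r$ and $\sigma$, and the sum is over its gaps. The largest gap is $\varphi=r\sigma-r-\sigma$, and $1\le\varphi<b$. The right side is the transform of $y\mapsto\mathbf 1_S(y)-y/b$ on $[0,b)$. This function takes the value $1$ at $0$ and $-\varphi/b$ at $\varphi$. So $\osc\nabla_\sigma\Phi\ge1+\varphi/b$, and \eqref{eq:Phiosc1} gives $b-a\varphi\ge\sqrt{ab}$. In particular $b>a$, so $\sqrt{ab}>a$ and
\[
b>a(\varphi+1)=a(r-1)(\sigma-1).
\]

Write $ar\sigma\pm1=mb$ with $m\ge1$. For coprime $r,\sigma\ge2$ we have $r\sigma\le3(r-1)(\sigma-1)$. So $mb\le3(b-1)+1$, and $m\le2$. If $m=2$, then $r$ and $\sigma$ are odd, so $r\sigma\le2(r-1)(\sigma-1)$. This gives $2b\le2(b-1)+1$, which is false. Hence $m=1$.
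\end{proof}

\subsection{The second pair of intervals}

\begin{lemma}\label{lem:return}
Let $s\ge3$. Suppose that $r\ge1$ satisfies $r\rho\equiv\pm s\pmod b$, $\gcd(r,s)=1$ and $r(s-1)<b$. Then $2b\equiv\pm r\pmod s$.
\end{lemma}

\begin{proof}
Multiplication by the unit $r$ carries $[0,s)$ to $\{0,r,\dots,(s-1)r\}\subset[0,b)$, and it carries one of the steps $\pm\rho$ to the step $s$. Each passage of $y\mapsto y+s$ through $[0,b)$ visits one full residue class modulo $s$, so it meets exactly one of the points $jr$. The class changes by $-b$ from one passage to the next. The first return map to $[0,s)$ is therefore the rotation of $\Z/s$ by $c\equiv-br^{-1}$.

By Lemma~\ref{lem:interlace}, this rotation moves $[0,\nu)$ off itself. Since $s=2\nu+1$, we get $c\equiv\nu$ or $\nu+1$. That is, $2c\equiv\pm1\pmod s$.
\end{proof}

\begin{prop}\label{prop:admissible}
The triple $(a,b,s)$ is admissible.
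\end{prop}

\begin{proof}
If $s=1$, it is of Type 0. Assume that $s\ge3$. When $\sigma\ge2$, let $r$ be given by Lemma~\ref{lem:r}.

\emph{Case 1: $\sigma\ge2$ and $r=1$.} Then $\rho\equiv\pm s$ and $as\equiv\pm1\pmod b$, and Lemma~\ref{lem:return} gives $2b\equiv\pm1\pmod s$. Choose $\beta=\pm b$ so that $l=(2\beta+1)/s$ is an integer. It is odd, and $|l|\ge3$ because $s<b$. Also $a\equiv\pm l\pmod b$. This is Type 1.

\emph{Case 2: $\sigma=s$ and $r\ge2$.} Lemma~\ref{lem:b} gives $b=ars\pm1$, and then Lemma~\ref{lem:return} gives $r\equiv\pm2\pmod s$. Change the sign of $r$, if necessary, so that $r\equiv2\pmod s$. Then choose $\alpha=\pm a$ with $|\alpha rs+1|=b$. This is Type 2.

In the remaining cases $s=b-\sigma$. By Lemma~\ref{lem:interlace}, adding $\rho$ moves $[0,\nu)$ off itself in $\Z/b$. So $\nu\le\rho\le b-\nu$, that is,
\begin{equation}\label{eq:e}
e:=|2\rho-b|\le\sigma+1 .
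\end{equation}

\emph{Case 3: $\sigma=1$.} Then $b=s+1\ge4$ is even and $\rho\equiv a\pmod b$. Since $\rho$ is a unit, \eqref{eq:e} forces $\rho=b/2\pm1$, with $b/2$ even. This is Type 3.

\emph{Case 4: $s=b-\sigma$ and $\sigma,r\ge2$.} Write $b=ar\sigma+\eta$ with $\eta=\pm1$. We have $re\equiv\pm2\sigma\pmod b$. If $re=2\sigma$, then $r=2$, so $b$ and $\sigma$ are both odd and $s$ is even. This is impossible. Hence one of $re\pm2\sigma$ is a nonzero multiple of $b$, and \eqref{eq:e} gives
\[
ar\sigma+\eta\le r\sigma+r+2\sigma .
\]
If $a\ge3$, this implies $(r-1)(2\sigma-1)\le2$, which is false. So $a=2$. Then $b$ is odd, $\sigma$ is even, $r$ is odd, and the inequality reads $(r-2)(\sigma-1)\le2-\eta$. Its solutions are
\[
(r,\sigma,b)=(3,2,11),\ (3,2,13),\ (5,2,19),\ (3,4,23).
\]
For the first, $\rho=8$ and $e=5$, which violates \eqref{eq:e}. The other three are the sporadic triples.
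\end{proof}

\section{Determining $p$ and the Alexander polynomial}\label{sec:p}

\begin{lemma}\label{lem:p}
If $K$ has admissible type $(a,b,s)$, then $p$ is given by the corresponding row of Table~\ref{table}. If $s>1$, then $|p|\le2q-3$.
\end{lemma}

\begin{proof}
We have $k\equiv\pm1\pmod{2a}$ and $ks\equiv\pm1\pmod{2b}$. So Lemma~\ref{lem:linking} gives
\begin{equation}\label{eq:cong}
p-2q\equiv1\pmod{4a},\qquad s^2(p-2q)\equiv1\pmod{4b}.
\end{equation}
These congruences determine $p$ modulo $4q$. Also $|p|\le2q+1$ by Proposition~\ref{prop:osc}. If $s=1$, it follows that $p=1\pm2q$. If $s>1$, it suffices to check that the tabulated value $p_0$ satisfies \eqref{eq:cong} and $|p_0|\le2q-3$.

\emph{Type 1.} Modulo $4q$,
\[
p_0-2q\equiv1+\alpha(l-s+2\beta)=1+\alpha(l-1)(s+1).
\]
Since $4\mid(l-1)(s+1)$, this is $1$ modulo $4a$. Modulo $4b$ it is $1+(l-1)(ls+l)\equiv l^2$, and $l^2s^2\equiv1$. As $b\ge4$, we have $|l|+s\le3+\frac13|l|s\le2b-2$. So $|p_0|\le1+a(2b-2)\le2q-3$.

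\emph{Type 2.} Put $w=(r-2)/s$. Then $p_0-2q\equiv1+\alpha(2\alpha r+rs-w+2\beta)\pmod{4q}$, and
\[
2\alpha r+rs-w+2\beta=2(\alpha r+1)(s+1)+w(s^2-1)\equiv0\pmod4 .
\]
This gives the first congruence. The second follows from the identity $s^2p_0=1+\beta(s^2+2\alpha s-1)$. Finally, $|w|\le|r|$ and $b\ge5$, so
\[
|2\alpha r+rs-w|\le\tfrac43a|r|s\le\tfrac43(b+1)\le2b-2 .
\]
Again $|p_0|\le2q-3$.

\emph{Type 3.} Here $a$ is odd and $4\mid b$. So $1-2q\equiv1\pmod{4a}$, and $s^2\equiv1-2q\equiv1+2b\pmod{4b}$. This gives \eqref{eq:cong}.

\emph{Sporadic.} The values of $p_0-2q$ are $-55$, $-71$ and $-79$. All are $1$ modulo $8$. Multiplied by $11^2$, $17^2$ and $19^2$, they become $1$ modulo $52$, $76$ and $92$, respectively.
\end{proof}

\begin{lemma}\label{lem:Alex}
Suppose that $K$ and $K_0$ have the same type $(a,b,s)$, and that both have $Y=Q(a,b;p)$ as their $4q$--surgery. Then $\Delta_K=\Delta_{K_0}$.
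\end{lemma}

\begin{proof}
Identify the two surgeries by a homeomorphism that respects the decompositions $N\cup M$. It matches the two classes $x$ up to sign and addition of $h$. So the meridians satisfy $\mu_0=\lambda\mu$, where $\lambda\equiv\pm1\pmod{2a}$ and $\lambda\equiv\pm1\pmod{2b}$, with independent signs. We claim that multiplication by one of $\pm\lambda$ on $H_1(Y)$ is induced by a homeomorphism.

For suitable $d_1,d_2$ there is a presentation
\[
\pi_1(Y)=\langle x,y_1,y_2,h\mid xhx^{-1}h,\ [y_i,h],\ y_1^{a}h^{d_1},\ y_2^{b}h^{d_2},\ x^2y_1y_2\rangle .
\]
Consider the two substitutions
\[
x\mapsto xh\qquad\text{and}\qquad x\mapsto xy_1,\quad y_1\mapsto(xy_1)^{-1}y_1^{-1}(xy_1),
\]
each fixing the generators not shown. Both preserve the relations. The first is clearly invertible, and the square of the second is conjugation by $y_2^{\pm1}$. So both are automorphisms. Since $Y$ is Haken, they are induced by homeomorphisms~\cite{Waldhausen}.

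On $H_1(Y)$ the first is multiplication by $1+2q$. The second sends $x$ to $x+y_1=-x-y_2$, where $y_1\in2bH_1(Y)$ and $y_2\in2aH_1(Y)$. So it is multiplication by a unit that is $1$ modulo $2b$ and $-1$ modulo $2a$. These two units and $-1$ generate all the possible $\lambda$, which proves the claim.

The invariance of torsion now gives $\Delta_K(\zeta)\doteq\Delta_{K_0}(\zeta)$ at all $4q$--th roots of unity $\zeta\ne1$. That is, for a sign $\epsilon$ and integers $m,c$,
\[
\Delta_K(T)\equiv\epsilon T^m\Delta_{K_0}(T)+c\,(1+T+\dots+T^{4q-1})\pmod{T^{4q}-1}.
\]
Setting $T=1$ gives $\epsilon=1$ and $c=0$. Differentiating at $T=1$ then gives $m\equiv0\pmod{4q}$. Both polynomials have degree less than $2q$ by Lemma~\ref{lem:genus}, so they are equal.
\end{proof}

\section{Primitive/Seifert-fibered knots with surgeries over $\RP^2$}\label{sec:knots}

We now realize every entry of Table~\ref{table}. For a curve $J$ on the boundary of a genus two handlebody $H$, let $H[J]$ be the result of attaching a two-handle along $J$. The curve is \emph{primitive} if $H[J]$ is a solid torus. A knot in $S^3$ is \emph{P/SF} if it lies on a genus two Heegaard surface, is primitive on one side, and has $H[J]$ Seifert fibered on the other. It is \emph{P/P} if it is primitive on both sides. In any closed manifold with Heegaard splitting $H\cup H'$, surgery on $J\subset\partial H$ along the surface framing gives $H[J]\cup H'[J]$; see \cite{Dean}.

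Our plan is to draw a curve $J$ on a Heegaard surface of a Seifert fibered space over $\RP^2$, and to show that this surgery is simply connected.

\subsection{A family of curves}
Fix coprime integers $a\ge2$ and $d$. Take the quotient of $\R\times[-1,1]\times\R$ by
\[
(u,v,z)\mapsto(u+1,-v,-z),\qquad(u,v,z)\mapsto(u,v,z+1).
\]
This is the orientable circle bundle over the M\"obius band. We will modify it by a surgery on the fiber over $(u,v)=(\frac12,0)$ and call the result $E$.

Remove a thin neighborhood of the arc $\tau=\{u=0,\ z=0\}$ from $E$, and call what remains $H$. Cutting $H$ along the disk $\{u=0,\ 0<z<1\}$ leaves the solid torus $\{0\le u\le1\}$. So $H$ is a genus two handlebody. We use this disk as the base point of $\pi_1(H)$.

Let $A$ be the path $\{0\le u\le1,\ v=1,\ z=\frac12\}$. We base loops in the solid torus at its end $u=1$. Let $h$ be the fiber, oriented by increasing $z$. Let $C$ be the loop for which the path $\{0\le u\le1,\ v=-1,\ z=\frac12\}$ represents $AC$. Choose the surgery so that
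\[
h=B^a,\qquad C=B^d,
\]
where $B$ is the core of the solid torus. Then $E$ is Seifert fibered over the M\"obius band with one exceptional fiber of index $a$, and $\pi_1(H)$ is free on $A$ and $B$. Put $G=A^2C$.

The torus $\partial E$ is the $(u,z)$--plane $\{v=1\}$ modulo $2\Z\times\Z$, and the ends of $\tau$ are the integer points. Consider a path that crosses the strip $i\le u\le i+1$ from the segment $\{i\}\times(j_i,j_i+1)$ to the segment $\{i+1\}\times(j_{i+1},j_{i+1}+1)$. For odd $i$, this strip is the side $v=-1$ of the solid torus, with $z$ reversed. So in $\pi_1(H)$ the path reads
\begin{equation}\label{eq:rule}
Ah^{\,j_{i+1}-j_i}\quad(i\text{ even}),\qquad ACh^{\,j_i-j_{i+1}}\quad(i\text{ odd}).
\end{equation}

Fix $c\ge2$ and $m\ge1$, and put $s=2cm-1$. Let $\omega$ be the straight segment from $(0,0)$ to $(s,m)$. Since $\gcd(s,2m)=1$, it is half of a simple closed geodesic in $\partial E$, and it joins the two ends of $\tau$. Move its ends so that it starts just above $(0,0)$ and finishes just below $(s,m)$. Close it up by the arc just above $\tau$ on the tube around $\tau$. This gives a simple closed curve $J\subset\partial H$. For this curve $j_i=\lfloor i/2c\rfloor$ for $0\le i\le s$, so by \eqref{eq:rule} it reads
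\[
R=(G^ch^{-1})^{m-1}G^{c-1}A .
\]
The boundary of $H[J]$ is a torus that contains the complement of a neighborhood of $\omega$ in $\partial E$. This identifies its first homology with $H_1(\partial E)$.

\begin{lemma}\label{lem:peripheral}
In $\pi_1(H[J])=\langle A,B\mid R\rangle$, the elements
\[
U=Ah,\qquad V=A^{-1}G^c
\]
are the images of a basis of $\pi_1(\partial H[J])$. The corresponding classes in $H_1(\partial E)$ have $u$--displacements $2(1-cm)$ and $2(cm+c-1)$.
\end{lemma}

\begin{proof}
Let $\ell_1$ and $\ell_2$ be the straight loops from $(0,-\varepsilon)$ with displacements $(2s,2m)$ and $(2c,1)$, where $\varepsilon>0$ is small. They form a basis of $H_1(\partial E)$ because $s-2cm=-1$. The loop $\ell_1$ is parallel to the geodesic containing $\omega$. The loop $\ell_2$ meets that geodesic once, just to the left of $(0,0)$, which is in the half complementary to $\omega$. So both loops miss $J$, and they form a basis of $\pi_1(\partial H[J])$.

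For $\ell_2$ we have $j_0=-1$ and $j_1=\dots=j_{2c}=0$. So it reads $Ah\cdot ACG^{c-1}=UV$. For $\ell_1$ we have $j_0=-1$, and $j_i=\lfloor i/2c\rfloor$ and $j_{s+i}=m+\lfloor i/2c\rfloor$ for $0<i\le s$. Since $s$ is odd, it reads
\[
\big(AhA^{-1}R\big)\cdot\big(Ah^{-1}A^{-1}(VU)^{m-1}V\big).
\]
When $R=1$, this is $U^{-1}(UV)^m$. Hence $U=\ell_2^m\ell_1^{-1}$ and $V=U^{-1}\ell_2$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:construct}
Let $r,r'$ be coprime integers, and put $b'=r(1-cm)+r'(cm+c-1)$. Suppose that $b=|b'|\ge2$ and that the group
\[
\Pi=\langle A,B\mid R,\ U^rV^{r'}\rangle
\]
is trivial. Then some P/SF knot $K_0\subset S^3$ has a $4ab$--surgery of the form $Q(a,b;p)$ and has type $(a,b,s)$.
\end{prop}

\begin{proof}
Let $Y_0$ be the Dehn filling of $E$ along the class $U^rV^{r'}$. This class meets the fiber $b$ times, so $Y_0$ is Seifert fibered over $\RP^2$ with indices $a$ and $b$. The union $H'$ of the filling solid torus and the neighborhood of $\tau$ is a handlebody. Let $J'$ be a meridian circle of the tube around $\tau$. It bounds a disk in $H'$ and meets $J$ once. So $H'[J]$ is a solid torus, and its meridian is the filling class. The surface framed surgery on $J$ therefore has fundamental group $\Pi$. By the Poincar\'e conjecture~\cite{MorganTian}, it is $S^3$.

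Let $K_0\subset S^3$ be the dual knot. Then $Y_0$ is an integral surgery on $K_0$. After mirroring, if necessary, the slope is $4ab$.

To see that $K_0$ is P/SF, push $J$ into $H'$ before the surgery. It is a core of $H'$, so $H'$ becomes a new handlebody, in which the original curve $J$ bounds a disk. The curve $J'$ is primitive in this handlebody and is isotopic to $K_0$. On the other side, $H[J']=E$ is Seifert fibered.

In $H_1(Y_0)\cong\Z/4ab$, we may take $x=A$ and $\mu=[J]$. Then
\[
\mu=A+(cm-1)G-(m-1)h=sA+(cm-1)C-(m-1)h .
\]
Since $aB=h$ has order $2$, the classes $B$, $C$ and $h$ are divisible by $2b$. The class $G$ is the horizontal curve in $\partial E$, so $b'G$ is a multiple of $h$. Hence $G$ and $h$ are divisible by $2a$. So $\mu\equiv x\pmod{2a}$ and $\mu\equiv sx\pmod{2b}$.
\end{proof}

\subsection{Realizing the admissible triples}

\begin{prop}\label{prop:realize}
Every admissible triple $(a,b,s)$ with $s>1$ is the type of a P/SF knot.
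\end{prop}

\begin{proof}
In each case we choose $c,m,d,r,r'$ so that $\Pi$ is cyclic with trivial abelianization, and apply Proposition~\ref{prop:construct}.

\emph{Types 1 and 2.} Take $m=1$ and $c=(s+1)/2$. In Type 1, take $r=1$ and $b'=-\beta$. In Type 2, take $r$ as in Table~\ref{table} and $b'=\beta$. In both cases $2b'\equiv r\pmod s$, and there is an integer $d$ with
\begin{equation}\label{eq:det}
ars+db'=\pm1 .
\end{equation}
In Type 2 we have $d=\pm1$. The congruence shows that $b'=r(1-c)+r's$ for an integer $r'$. Equation~\eqref{eq:det} shows that $\gcd(a,d)=\gcd(r,r')=1$.

The relation $R=1$ says that $A=G^{1-c}$. Hence $C=V=G^s$, and
\[
\Pi=\langle G,B\mid G^s=B^d,\ (G^{1-c}B^a)^rG^{sr'}\rangle .
\]
If $d=\pm1$, then $G$ generates $\Pi$. If $r=1$, then both $G^s$ and $G^{b'}$ are powers of $B$. Since $\gcd(s,b')=1$, $B$ generates $\Pi$. In either case $\Pi$ is cyclic of order $|ars+db'|=1$.

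\emph{Type 3 and the sporadic triples.} Take $(r,r')=(-1,1)$, so that $b=2cm+c-2$. The relation $U=V$ says that $A^2h=G^c$. Since $A^2=GC^{-1}$, it is equivalent to
\[
G^{c-1}=B^{a-d}.
\]
The relation $R=1$ expresses $A$ in terms of $G$ and $B$. So $\Pi$ is cyclic if $c=2$ or $a-d=1$. In the abelianization, eliminating $A$ turns $G=A^2C$ into $(2cm-1)G=(2(m-1)a+d)B$. So the abelianization has order
\begin{equation}\label{eq:order}
\big|(2cm-1)(a-d)-(c-1)\big(2(m-1)a+d\big)\big| .
\end{equation}

For Type 3, take $c=2$ and $m=b/4$, so that $s=b-1$. Then \eqref{eq:order} is $|(2m+1)a-4md|$. Since $a\equiv\pm(2m+1)$ and $(2m+1)^2\equiv1\pmod{4m}$, we can choose $d$ to make this $1$. Such a $d$ is prime to $a$.

For the sporadic triples, take $a=2$, $d=1$ and $(c,m)=(3,2),(3,3),(5,2)$. These give $(b,s)=(13,11),(19,17),(23,19)$. The order \eqref{eq:order} is $|11-10|$, $|17-18|$ and $|19-20|$, respectively.
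\end{proof}

\begin{ex}
In Type 1, let $l=3$, $s=5$ and $\alpha=3$, so that $b=7$ and $p=-5$. Then $b'=-7$ and $d=2$, and $\Pi=\langle G,B\mid G^5=B^2,\ G^7=B^3\rangle$. The relations give $B=G^2$ and then $G=1$. By Lemma~\ref{lem:p}, the $84$--surgery on the resulting knot is $Q(3,7;-5)$.
\end{ex}

\begin{lemma}\label{lem:cables}
Let $a,b\ge2$ be coprime. The $(2,2q\pm1)$--cables of the torus knot $T(a,b)$ have type $(a,b,1)$, and their $4q$--surgeries are $Q(a,b;1\pm2q)$.
\end{lemma}

\begin{proof}
The slope $4q$ has distance two from the cabling slope $4q\pm2$. So the surgered cable space fibers over a disk with two cone points of order $2$, and is a copy of $N$. The cable has winding number two, so the rational longitude $h$ of $N$ is glued to the slope $q=ab$ of $T(a,b)$. This is the fiber slope of the torus knot exterior. Hence the surgery is $Q(a,b;p)$ for some $p$.

By Lemma~\ref{lem:linking} and the cabling formula for the Alexander polynomial, $|p|=2q\pm1$. The cable has an admissible type by Propositions~\ref{prop:two} and~\ref{prop:admissible}. Lemma~\ref{lem:p} now forces $s=1$ and $p=1\pm2q$.
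\end{proof}

These cables are among Berge's P/P knots~\cite{Berge}.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
The first statement is Propositions~\ref{prop:two} and~\ref{prop:admissible}. For the converse, Lemma~\ref{lem:cables} handles $s=1$. For $s>1$, Proposition~\ref{prop:realize} gives a P/SF knot of type $(a,b,s)$, and Lemma~\ref{lem:p} shows that its surgery has the tabulated value of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every manifold in Table~\ref{table} is realized, by Theorem~\ref{thm:type}. Conversely, suppose that $Y$ is a positive integral surgery on $K$. Then $H_1(Y)$ is cyclic and the slope is $4q$. By Theorem~\ref{thm:type} and Lemma~\ref{lem:p}, $n=2$, the knot $K$ has an admissible type, and $Y$ is the corresponding entry of Table~\ref{table}. Theorem~\ref{thm:type} provides a P/P or P/SF knot $K_0$ with the same type and the same surgery. Lemma~\ref{lem:Alex} gives $\Delta_K=\Delta_{K_0}$. Both are L-space knots, so $\wh{HFK}(K)\cong\wh{HFK}(K_0)$ by \cite{OSzLens}.
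\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:all} and~\ref{cor:hyp}]
The surgered manifold is a rational homology sphere, so after mirroring we may assume that the slope is positive. For $n\ge2$, Corollary~\ref{cor:all} is Theorem~\ref{thm:main}. For $n\le1$, the manifold has cyclic first homology, so it is a lens space or a prism manifold, and the statement is proved in \cite{GreeneLens,PrismI,PrismII,PrismIII}. In Corollary~\ref{cor:hyp}, the manifold contains the Klein bottle in $N$. So the slope is integral by \cite{GL}, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{PrismI} W. Ballinger, C. Hsu, W. Mackey, Y. Ni, T. Ochse and F. Vafaee, \emph{The prism manifold realization problem}, arXiv:1612.04921.

\bibitem{PrismII} W. Ballinger, Y. Ni, T. Ochse and F. Vafaee, \emph{The prism manifold realization problem II}, arXiv:1710.00089.

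\bibitem{PrismIII} W. Ballinger, Y. Ni, T. Ochse and F. Vafaee, \emph{The prism manifold realization problem III}, arXiv:1808.05321.

\bibitem{Berge} J. Berge, \emph{Some knots with surgeries yielding lens spaces}, arXiv:1802.09722.

\bibitem{BergeKang} J. Berge and S. Kang, unpublished classification of P/SF knots in $S^3$, as described in \cite{PrismI}.

\bibitem{BGW} S. Boyer, C. McA. Gordon and L. Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013).

\bibitem{Dean} J. Dean, \emph{Small Seifert-fibered Dehn surgery on hyperbolic knots}, Algebr. Geom. Topol. 3 (2003).

\bibitem{DEMM} A. Deruelle, M. Eudave-Mu\~noz, K. Miyazaki and K. Motegi, \emph{Networking Seifert surgeries on knots IV: Seiferters and branched coverings}, arXiv:1202.4211.

\bibitem{DeYeso} R. DeYeso III, \emph{Integral Klein bottle surgeries and Heegaard Floer homology}, arXiv:2009.10197.

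\bibitem{Donaldson} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$--manifold topology}, J. Differential Geom. 26 (1987).

\bibitem{EM} M. Eudave-Mu\~noz, \emph{On hyperbolic knots with Seifert fibered Dehn surgeries}, Topology Appl. 121 (2002).

\bibitem{GL} C. McA. Gordon and J. Luecke, \emph{Dehn surgeries on knots creating essential tori, I}, Comm. Anal. Geom. 3 (1995).

\bibitem{GreeneLens} J. E. Greene, \emph{The lens space realization problem}, Ann. of Math. 177 (2013).

\bibitem{GreeneCabling} J. E. Greene, \emph{L-space surgeries, genus bounds, and the cabling conjecture}, J. Differential Geom. 100 (2015).

\bibitem{Kadokami} T. Kadokami, \emph{Reidemeister torsion of Seifert fibered homology lens spaces and Dehn surgery}, Algebr. Geom. Topol. 7 (2007).

\bibitem{MM} K. Miyazaki and K. Motegi, \emph{Seifert fibred manifolds and Dehn surgery}, Topology 36 (1997).

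\bibitem{MorganTian} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monogr. 3, 2007.

\bibitem{NiWu} Y. Ni and Z. Wu, \emph{Correction terms, $\Z_2$--Thurston norm, and triangulations}, Topology Appl. 194 (2015).

\bibitem{NiZhang} Y. Ni and X. Zhang, \emph{Finite Dehn surgeries on knots in $S^3$}, Algebr. Geom. Topol. 18 (2018).

\bibitem{Orlik} P. Orlik, \emph{Seifert manifolds}, Lecture Notes in Math. 291, Springer, 1972.

\bibitem{OSzAbs} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).

\bibitem{OSzLens} P. Ozsv\'ath and Z. Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem{OSzRat} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. 11 (2011).

\bibitem{Sos} V. T. S\'os, \emph{On the distribution mod $1$ of the sequence $n\alpha$}, Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math. 1 (1958).

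\bibitem{Turaev} V. Turaev, \emph{Torsions of $3$--dimensional manifolds}, Progr. Math. 208, Birkh\"auser, 2002.

\bibitem{Waldhausen} F. Waldhausen, \emph{On irreducible $3$--manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\end{thebibliography}

\end{document}
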